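\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\bn{\mathbf n}
\def\bp{\mathbf p}
\newcommand{\saw}[1]{\langle #1\rangle}

\title{Sawtooth pendulums and outer billiards on caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a periodically kicked pendulum with a sawtooth restoring force, and give
conditions under which an open set of its solutions gains speed linearly. Outer billiards
about a convex table with a flat side can be written exactly as such a pendulum. This lets us
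answer the Moser--Neumann question for almost every circular cap: outside a set of
parameters of Hausdorff dimension zero, a circular segment whose arc is at most $320^\circ$
has an open set of orbits escaping to infinity. The same holds for the caps cut from
\emph{any} analytic oval by parallel lines. It also holds, with at most one exception, for
every stadium whose straight sides are at least half as long as the radius of its ends.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns unbounded orbits of outer billiards about tables with a flat side. We
first prove an acceleration theorem for a differential equation with a discontinuous force.
Its proof comes down to cancellation in Birkhoff sums over a rotation of the torus. We then
show that outer billiards is governed by this equation, and obtain open sets of escaping
orbits for circular segments, for caps of general ovals, and for stadia.

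For $y\in\R$, let $\saw y$ be the representative of $y$ modulo $1$ in $[-1/2,1/2)$, and let
$\|y\|=|\saw y|$. Fix $K\in(0,4)$, $a\in\{0,1/2\}$, and two functions
$\rho_0,\rho_1:\R\to\R$ which are $2$-periodic and piecewise $C^2$. Here \emph{piecewise
$C^2$} means that a period is divided into finitely many intervals, on each of which the
function is $C^2$ up to the endpoints. The \emph{sawtooth pendulum} with these data is
\begin{align}
	\ddot y&=-\rho_0(t)\saw{y}-\rho_1(t)\saw{y+1/2} &&\text{for } t\notin\Z,\label{eqn:flow}\\
	\dot y(n^+)-\dot y(n^-)&=-K\saw{y(n)-an} &&\text{for } n\in\Z.\label{eqn:kick}
\end{align}
A \emph{solution} starting at $N\in\Z$ is a continuous function $y$ whose derivative is
positive and Lipschitz between consecutive integers, which satisfies (\ref{eqn:flow}) almost
everywhere, and which at each integer $n>N$ satisfies (\ref{eqn:kick}) and
$y(n)-an\notin\Z+1/2$. Its initial condition is $(y(N),\dot y(N^+))$.

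When $\rho_0=\rho_1=0$, this is the sawtooth standard map. An \emph{accelerator mode} for $K$
is a periodic sequence $s_n\in(-1/2,1/2)$, with negative sum over a period, such that
\[
	s_{n+1}-(2-K)s_n+s_{n-1}\in\Z\quad\text{for all } n.
\]
Define $\nu\in(0,1/2)$ by $2\cos2\pi\nu=2-K$. Call a pair $(\nu,\sigma)$ \emph{Diophantine}
if there are $c,\gamma>0$ with
\begin{equation}\label{eqn:dioph}
	\|m\nu+k\sigma\|\ge c\,(|m|+|k|)^{-\gamma}\quad\text{for all } m,k\in\Z\text{ with }m\ne0.
\end{equation}
This depends only on $\sigma$ modulo $1$, and $\sigma$ is allowed to be rational. Our first
result is:

\begin{theorem}\label{theorem:pendulum}
	Suppose that there is an accelerator mode for $K$, and that $(\nu,\sigma)$ is Diophantine
	for every time $\sigma$ at which $\rho_0$ or $\rho_1$ jumps. Then there are $\alpha>0$,
	$N\in\Z$, and a non-empty open set of initial conditions at time $N$, whose solutions exist
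	for all $t\ge N$ and satisfy $\dot y(t)=\alpha t+O(1)$ uniformly.
\end{theorem}

Accelerator modes of periods $1$ and $3$ can be written down, which gives the form of the
theorem used in our applications.

\begin{corollary}\label{cor:range}
	Suppose that $1<K<4$ and $K\ne2$, and that $(\nu,\sigma)$ is Diophantine for every time
	$\sigma$ at which $\rho_0$ or $\rho_1$ jumps. Then the conclusion of Theorem
	\ref{theorem:pendulum} holds.
\end{corollary}

No arithmetic condition is left when $\rho_0$ and $\rho_1$ are continuous. Accelerator modes
of the sawtooth standard map itself are well known; see for instance \cite{DanaRoitberg}. The
description of its orbits by an integer-valued linear recurrence is due to Percival--Vivaldi
\cite{PercivalVivaldi}.

We apply these results to \emph{outer billiards}. The outer billiard map $T$ about a convex
table $P\subset\R^2$ reflects a point $x\notin P$ in the point where a supporting line through
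$x$ touches $P$; see Section \ref{sec:background}. Moser and Neumann asked whether $T$ can
have unbounded orbits, and Moser raised the question for piecewise smooth tables in particular
\cite{Moser73,Moser78}. All orbits are bounded if $\partial P$ is $C^6$ with positive
curvature \cite{Moser73,Douady}, or if $P$ is a quasi-rational polygon
\cite{VivaldiShaidenko,Kolodziej,GutkinSimanyi}. Schwartz \cite{Kites} found the first
unbounded orbits, for irrational kites.

Say that $P$ has an \emph{escaping ball} if there are an open disk $U$ and constants $c,C>0$
such that all forward iterates of $T$ are defined on $U$ and, for all large $j$,
\[
	c\sqrt j\le|T^jx|\le C\sqrt j\quad\text{for every }x\in U.
\]
Since $T$ is injective and preserves area, the points which escape to infinity then fill an
infinite area. Dolgopyat--Fayad \cite{DolgopyatFayad} proved that the half-disk has an open
set of escaping orbits; see \cite{Dolgopyat} for a survey of related results and open
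questions. The other circular segments are the natural next case. It is remarked in \cite{Li}
and \cite{Sorrentino} that the result extends to segments close to the half-disk, but we know
of no unbounded orbit in the literature for a segment far from it. In the opposite direction,
Li \cite[Theorem 2]{Li} found a sequence of segments (there called sectors), tending to the
full disk, whose escaping sets have measure zero.

\begin{theorem}\label{theorem:segments}
	Let $S_\theta$ be the convex hull of an arc of the unit circle of angle $2\theta$. Then
	$S_\theta$ has an escaping ball for every $\theta\in(0,8\pi/9]$ outside a set of Hausdorff
	dimension zero. It has one whenever $\theta\le\pi/2$ and $\cos\theta$ is rational.
\end{theorem}

Neither the circle nor the mirror symmetry is needed. An \emph{analytic oval} is a convex body
with real-analytic boundary of positive curvature. A line through its interior cuts it into
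two pieces. We call a piece a \emph{cap} if the tangent turns by at most $\pi$ along its
curved side. At least one of the two pieces is a cap.

\begin{theorem}\label{theorem:caps}
	Fix an analytic oval and a direction. For all lines in this direction which meet the
	interior of the oval, outside a set of Hausdorff dimension zero, the cap cut off by the line
	has an escaping ball.
\end{theorem}

Our last application is to a table without corners. Schwartz \cite[Question 6.9]{Survey} asked
whether a strictly convex table, or a $C^1$ table, can have unbounded orbits. Sorrentino
\cite{Sorrentino} recently produced escaping orbits for a Baire generic centrally symmetric
table with both properties. The radius of curvature of those tables is a singular measure.
The stadium is not strictly convex, but it is an explicit, piecewise analytic $C^{1,1}$
table, and we obtain an open set of orbits.

\begin{theorem}\label{theorem:stadium}
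	Consider the stadium consisting of the points within distance $1$ of a segment of length
	$\ell$. It has an escaping ball for every $\ell\ge1/2$, with at most one exception.
\end{theorem}

The mechanism of escape is the one discovered by Dolgopyat--Fayad: the dynamics at infinity
has an elliptic accelerating orbit, and the true dynamics differs from it by $O(1/n)$ on the
$n$-th turn. These errors are not summable, so they have to be shown to cancel. The pendulum
shows that they come only from the jumps of the radius of curvature. For the half-disk, the
jumps occur at the time $\sigma=1/2$ and the resulting terms are periodic. For a general cap
they are quasi-periodic and merely Lipschitz, and we control them as Birkhoff sums.

The theorems do not cover all segments and stadia. We do not know whether the segments in the
exceptional set of Theorem \ref{theorem:segments} have unbounded orbits. We also leave out
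segments and stadia close to a disk, which correspond to small $K$. To treat these by Theorem
\ref{theorem:pendulum}, one would have to decide which $K<1$ have accelerator modes.

\section{Proof of Theorem \ref{theorem:pendulum}}\label{sec:pendulum}

Fix an accelerator mode $(s_n)$ and an \emph{even} period $p$ of it. Define a reference orbit
by
\[
	u_0=s_0,\qquad v_0=s_1-s_0,\qquad u_{n+1}=u_n+v_n,\qquad v_{n+1}=v_n-Ks_{n+1}.
\]
By induction, $u_n\equiv s_n$ modulo $1$. The number $q=-K(s_1+\dots+s_p)$ is positive, and
summing the recurrence for $s_n$ over a period shows that it is an integer. With $\alpha=q/p$,
we have
\begin{equation}\label{eqn:reference}
	u_{n+p}\equiv u_n \bmod 1,\qquad v_{n+p}=v_n+q,\qquad v_n=\alpha n+O(1).
\end{equation}
In this section, implied constants depend only on $K,\rho_0,\rho_1$ and the mode.

The functions
\[
	b(y)=\tfrac12\saw y^2-\tfrac1{24},\qquad B(y)=\tfrac16\saw y^3-\tfrac1{24}\saw y
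\]
are $1$-periodic and Lipschitz. They satisfy $B'=b$, and $b'(y)=\saw y$ for $y\notin\Z+1/2$.
Put
\[
	V(t,y)=\rho_0(t)\,b(y)+\rho_1(t)\,b(y+1/2),
\]
so that (\ref{eqn:flow}) reads $\ddot y=-V_y$. Along a solution we use the corrected velocity
\[
	w=\dot y+\frac{V(t,y)}{\dot y}.
\]
The deviation of the solution from the reference orbit just after the $n$-th kick is
\[
	z_n=(\xi_n,\eta_n)=\big(y(n)-an-u_n,\ \ w(n^+)-a-v_n\big).
\]
Finally, let
\[
	L(\xi,\eta)=\big(\xi+\eta,\ \eta-K(\xi+\eta)\big),\qquad
	|(\xi,\eta)|^2=K\xi^2+K\xi\eta+\eta^2.
\]
This quadratic form is positive definite because $0<K<4$. We denote its inner product by
$(\cdot\,|\,\cdot)$. The map $L$ preserves the form and has determinant $1$ and trace $2-K$.
So $L$ is a rotation by $2\pi\nu$ for this inner product.

Theorem \ref{theorem:pendulum} amounts to keeping $z_n$ small forever, and we derive it from
the next proposition.

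\begin{proposition}\label{prop:recurrence}
	Under the hypotheses of Theorem \ref{theorem:pendulum}, there are $r_0>0$,
	$\epsilon\in(0,1)$, and uniformly bounded, uniformly Lipschitz maps $X_n:\R^2\to\R^2$ with
	the following properties.
	\begin{enumerate}
		\item\label{item:step} If $n$ is large enough, $\dot y(n^+)\ge1$, and $|z_n|\le r_0$,
		then the solution continues uniquely through the kick at time $n+1$. It satisfies
		$\dot y=\alpha n+O(1)$ from time $n^+$ to time $(n+1)^+$, and
		\[
			z_{n+1}=L\Big(z_n+\frac1nX_n(z_n)\Big)+O(n^{-2}).
		\]
		\item\label{item:cancel} Let $G_n(z)=2(z\,|\,X_n(z))$. For all $n,M\ge1$ and
		$|z|\le r_0$,
		\[
			\sum_{j=0}^{M-1}G_{n+j}(L^jz)=O(M^{1-\epsilon}).
		\]
	\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theorem:pendulum} assuming Proposition
	\ref{prop:recurrence}]
	Let $N=k_0^2$, where $k_0$ is large. Consider the initial conditions with $\dot y(N^+)>1$
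	and $|z_N|<r_0/2$. They form a bounded open set. This set contains
	$(u_N+aN,\,v_N+a)$, for which $|z_N|=O(1/N)$.

	Take such an initial condition. Suppose that $\dot y(n^+)\ge1$ and $|z_n|\le r_0$ for
	$N\le n<n_1$. By (\ref{item:step}), the solution continues through time $n_1$, with
	$\dot y(n_1^+)\ge1$. We show that $|z_{n_1}|\le r_0$. The theorem then follows from
	(\ref{item:step}) by induction.

	Since $L$ is an isometry, for $N\le n<n_1$ we have
	\[
		|z_{n+1}|^2-|z_n|^2=\frac1nG_n(z_n)+O(n^{-2}).
	\]
	Cut $[N,n_1]$ into blocks at the perfect squares. A block has the form $[n,n+M]$ with
	$n=k^2$ and $M\le2k+1$. Within it, $z_{n+j}=L^jz_n+O(M/n)$ and $1/(n+j)=1/n+O(M/n^2)$. The
	functions $G_n$ are uniformly bounded and uniformly Lipschitz on $\{|z|\le r_0\}$. Hence
	(\ref{item:cancel}) gives
	\[
		|z_{n+M}|^2-|z_n|^2=\frac1n\sum_{j=0}^{M-1}G_{n+j}(L^jz_n)+O\Big(\frac{M^2}{n^2}\Big)
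		=O(k^{-1-\epsilon}).
	\]
	Adding over the blocks, $|z_{n_1}|^2\le r_0^2/4+O(k_0^{-\epsilon})$, with a constant that is
	independent of $n_1$. This is less than $r_0^2$ if $k_0$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
	For $2<K<4$, the constant sequence $s_n=-1/K$ is an accelerator mode. For $1<K<2$, take the
	sequence of period $3$ with
	\[
		(s_{-1},s_0,s_1)=-\frac{1}{K(3-K)}\,(1,\ 1-K,\ 1).
	\]
	Its terms lie in $(-1/2,1/2)$ since $K(3-K)>2$ and $|1-K|<1$, and their sum is $-1/K$. The
	quantity $s_{n+1}-(2-K)s_n+s_{n-1}$ equals $-1$ for $n=0$ and equals $0$ for $n=\pm1$.
\end{proof}

There are no accelerator modes for $K=2$ or $K=1$, where the recurrence forces $s_{n+2}=-s_n$
and $s_{n+3}=-s_n$, respectively.

We need one lemma for each part of Proposition \ref{prop:recurrence}. Call a time a
\emph{break point} if it is an integer or an endpoint of one of the pieces of $\rho_0$ or
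$\rho_1$. The first lemma says that between break points a fast solution moves almost freely,
with velocity $w$.

\begin{lemma}\label{lemma:free}
	Let $y$ solve (\ref{eqn:flow}) on an open interval $I$ containing no break point, and
	suppose that $\dot y\ge v\ge1$ on $I$. Then for $t_1,t_2\in I$,
	\[
		w(t_2)-w(t_1)=O(v^{-2}),\qquad y(t_2)-y(t_1)=\int_{t_1}^{t_2}w\,dt+O(v^{-2}).
	\]
\end{lemma}

\begin{proof}
	The length of $I$ is at most $1$, and $\ddot y=O(1)$. For a $C^1$ function $f$ and a
	constant $c$, almost everywhere
	\[
		\frac{d}{dt}\,\frac{f\,B(y+c)}{\dot y^2}
		=\frac{f\,b(y+c)}{\dot y}+\frac{\dot f\,B(y+c)}{\dot y^2}
		-\frac{2f\,B(y+c)\,\ddot y}{\dot y^3}.
	\]
	So the integral of $f\,b(y+c)/\dot y$ over $[t_1,t_2]$ is $O(\|f\|_{C^1}v^{-2})$. Taking
	$f=\rho_i$ and $f=\dot\rho_i$ shows that the integrals of $V/\dot y$ and of $V_t/\dot y$ are
	$O(v^{-2})$. The second claim follows because $w-\dot y=V/\dot y$. The first follows because
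	\[
		\dot w=\ddot y+V_y+\frac{V_t}{\dot y}-\frac{V\ddot y}{\dot y^2}
		=\frac{V_t}{\dot y}+O(v^{-2}).\qedhere
	\]
\end{proof}

The second lemma is a standard Fourier estimate for Birkhoff sums. We assume that the mean
vanishes on every vertical circle, so that $\sigma$ may be rational.

\begin{lemma}\label{lemma:birkhoff}
	Let $(\nu,\sigma)$ be any Diophantine pair. There are $C>0$ and $\epsilon\in(0,1)$ with the
	following property. If $g:\R^2/\Z^2\to\R$ is $1$-Lipschitz and
	$\int_0^1g(\psi,\phi)\,d\phi=0$ for every $\psi$, then
	\[
		\Big|\sum_{j=0}^{M-1}g(\psi+j\sigma,\phi+j\nu)\Big|\le CM^{1-\epsilon}
		\quad\text{for all }\psi,\phi\text{ and }M\ge1.
	\]
\end{lemma}

\begin{proof}
	Let $g_H$ be the Fej\'er mean of $g$ of order $H$ in each variable. Then
	$\sup|g-g_H|=O(H^{-1/2})$. The function $g_H$ is a combination of the characters
	$e^{2\pi i(k\psi+m\phi)}$ with $|k|,|m|\le H$. Its coefficients are at most $\sup|g|\le1$ in
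	modulus, and those with $m=0$ vanish. By (\ref{eqn:dioph}), the Birkhoff sums of each
	remaining character are at most $\|m\nu+k\sigma\|^{-1}=O(H^\gamma)$. The sum in the lemma is
	therefore $O(MH^{-1/2}+H^{\gamma+2})$. Take $H=\lceil M^{1/(2\gamma+4)}\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recurrence}]
	Let $\Sigma$ be the finite set of $\sigma\in(0,1]$ such that $\rho_0$ or $\rho_1$ jumps
	somewhere in $\sigma+\Z$. For $\sigma\in\Sigma$, set
	\[
		e_\sigma=(-\sigma,1),\qquad \lambda_\sigma(\xi,\eta)=\xi+\sigma\eta,\qquad
		\psi_{n,\sigma}=u_n+\sigma v_n+a(n+\sigma).
	\]
	Write $\Delta V(t,y)=V(t^+,y)-V(t^-,y)$, and define
	\begin{equation}\label{eqn:X}
		X_n(z)=\frac1\alpha\sum_{\sigma\in\Sigma}
		\Delta V\big(n+\sigma,\ \psi_{n,\sigma}+\lambda_\sigma(z)\big)\,e_\sigma.
	\end{equation}
	These maps are uniformly bounded and uniformly Lipschitz. Let $\delta=1/2-\max|s_n|>0$, and
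	choose $r_0$ so that $|(\xi,\eta)|\le r_0$ implies $|\xi|\le\delta/2$.

	We begin with (\ref{item:step}). Since $\dot y(n^+)\ge1$, we have
	$\dot y(n^+)=w(n^+)+O(1)=\alpha n+O(1)$. The force in (\ref{eqn:flow}) is bounded, and the
	equation is linear as long as $y$ avoids $\frac12\Z$. For large $n$ we may thus solve it
	uniquely, one piece at a time, on $[n,n+1]$, and $\dot y=\alpha n+O(1)$ there. In particular
	$1/\dot y=1/(\alpha n)+O(n^{-2})$.

	At a break point $t\in(n,n+1)$, the velocity $\dot y$ is continuous and $w$ jumps by
	$\Delta V(t,y(t))/\dot y(t)$, which is $O(1/n)$. Lemma \ref{lemma:free} then gives
	$w=w(n^+)+O(1/n)$ on $(n,n+1)$, and
	\[
		y(n+\sigma)=y(n)+\sigma w(n^+)+O(1/n)=\psi_{n,\sigma}+\lambda_\sigma(z_n)+O(1/n).
	\]
	As $\Delta V$ is Lipschitz in $y$, the jump of $w$ at $n+\sigma$, for $\sigma\in\Sigma$ with
	$\sigma<1$, is $J_\sigma+O(n^{-2})$, where
	\[
		J_\sigma=\frac1{\alpha n}\,\Delta V\big(n+\sigma,\ \psi_{n,\sigma}+\lambda_\sigma(z_n)\big).
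	\]
	We define $J_1$ by the same formula if $1\in\Sigma$, and put $J_1=0$ otherwise. A second
	application of Lemma \ref{lemma:free} gives
	\begin{equation}\label{eqn:xi}
		\xi_{n+1}=\xi_n+\eta_n+\sum_{\sigma\in\Sigma}(1-\sigma)J_\sigma+O(n^{-2}).
	\end{equation}
	Now $\xi_n+\eta_n$ is the first coordinate of $Lz_n$, and $|Lz_n|\le r_0$. So
	$|\xi_{n+1}|<\delta$ for large $n$. It follows that $y(n+1)-a(n+1)\notin\Z+1/2$, and that
	the kick at time $n+1$ equals $-K(s_{n+1}+\xi_{n+1})$. The kick changes $1/\dot y$ by
	$O(n^{-2})$. Hence $w$ jumps at time $n+1$ by $-K(s_{n+1}+\xi_{n+1})+J_1+O(n^{-2})$. Since
	$v_{n+1}-v_n=-Ks_{n+1}$, we get
	\begin{equation}\label{eqn:eta}
		\eta_{n+1}=\eta_n+\sum_{\sigma\in\Sigma}J_\sigma-K\xi_{n+1}+O(n^{-2}).
	\end{equation}
	Together, (\ref{eqn:xi}) and (\ref{eqn:eta}) say that
	$z_{n+1}=L(z_n+\sum_\sigma J_\sigma e_\sigma)+O(n^{-2})$. This is (\ref{item:step}).

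	We turn to (\ref{item:cancel}), which is trivial if $\Sigma$ is empty. Fix $z$ with
	$|z|\le r_0$. Let $z(\phi)$ be $z$ rotated by $2\pi\phi$, in the sense for which
	$L^jz=z(j\nu)$. For $\sigma\in\Sigma$, consider the function
	\[
		g_\sigma(\psi,\phi)=\big(z(\phi)\,|\,e_\sigma\big)\;b\big(\psi+\lambda_\sigma(z(\phi))\big)
	\]
	on $\R^2/\Z^2$. Its Lipschitz constant is $O(1)$. The orthogonal reflection taking
	$e_\sigma$ to $-e_\sigma$ preserves arc length on the circle $\{z(\phi)\}$. It preserves
	$\lambda_\sigma$, because $\lambda_\sigma(e_\sigma)=0$, and it changes the sign of
	$(\cdot\,|\,e_\sigma)$. Therefore $\int_0^1g_\sigma(\psi,\phi)\,d\phi=0$ for every $\psi$.

	Writing $\Delta\rho_i$ for the jump of $\rho_i$, formula (\ref{eqn:X}) gives
	\[
		G_{n+j}(L^jz)=\frac2\alpha\sum_{\sigma\in\Sigma}\sum_{i=0}^1
		\Delta\rho_i(n+j+\sigma)\;g_\sigma\big(\psi_{n+j,\sigma}+i/2,\ j\nu\big).
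	\]
	Recall that $p$ is even. When $j$ increases by $p$, the coefficient
	$\Delta\rho_i(n+j+\sigma)$ does not change. By (\ref{eqn:reference}) and $ap\in\Z$, the
	argument of $g_\sigma$ moves by $(q\sigma,p\nu)$ modulo $\Z^2$. After splitting $j$ into
	residue classes modulo $p$, the sum in (\ref{item:cancel}) becomes a combination of at most
	$2p|\Sigma|$ Birkhoff sums over these rotations, with bounded coefficients and of length at
	most $M$. The pairs $(p\nu,q\sigma)$ are Diophantine since the pairs $(\nu,\sigma)$ are.
	Lemma \ref{lemma:birkhoff} finishes the proof.
\end{proof}

\section{Background on convex tables and outer billiards}\label{sec:background}

We fix notation for convex sets and refer to \cite[Sections 1.7 and 4.2]{Schneider} for the
facts stated here. A \emph{table} is a compact convex set $P\subset\R^2$ with non-empty
interior. Let $\bn(\phi)=(\cos\phi,\sin\phi)$, so that $\bn'(\phi)=(-\sin\phi,\cos\phi)$. The
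\emph{support function} and the \emph{width} of $P$ are
\[
	h(\phi)=\max_{x\in P}x\cdot\bn(\phi),\qquad W(\phi)=h(\phi)+h(\phi+\pi).
\]
The distribution $\mu=h+h''$ is a non-negative measure. An atom of mass $\ell$ at $\phi$
corresponds to a flat side of length $\ell$ with outward normal $\bn(\phi)$. Over a smooth arc
of positive curvature, the density of $\mu$ is the radius of curvature. Over the interior of
the interval of normals at a corner, $\mu$ vanishes. If $\phi$ is not an atom, then $h$ is
differentiable at $\phi$, and the supporting line $\{x\cdot\bn(\phi)=h(\phi)\}$ meets $P$ only
at $\bp(\phi)=h\bn+h'\bn'$.

The \emph{outer billiard map} is given by
\[
	T\big(\bp(\phi)+r\,\bn'(\phi)\big)=\bp(\phi)-r\,\bn'(\phi),
\]
where $r>0$ and $\phi$ is not an atom of $\mu$. It is defined on $\R^2\setminus P$, except
along one ray extending each flat side.

Put
\[
	\Omega=\int_0^\pi\frac{d\phi}{W(\phi)^2},\qquad
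	t(\phi)=\frac1\Omega\int_0^\phi\frac{du}{W(u)^2}.
\]
Then $t(\phi+\pi)=t(\phi)+1$. The polar body of the difference body $P-P$ has radial function
$1/W$. So $\Omega$ is its area, and $t(\phi)/2$ is the fraction of this area lying between the
directions $0$ and $\phi$. The variable $t$ is the natural time for the motion far from the
table; compare \cite{Tabachnikov}. For computations, the substitution $s=\tan\phi$ gives
\begin{equation}\label{eqn:Omega}
	\Omega=\int_{-\infty}^\infty\frac{ds}{\widetilde W(s)^2},\qquad
	\widetilde W(s)=\max_{x\in P}(x_1+sx_2)-\min_{x\in P}(x_1+sx_2).
\end{equation}

\section{Tables with a flat side}\label{sec:tables}

We work with two kinds of tables.

\begin{assumption}\label{assump:table}
	For some $\ell>0$ and some piecewise $C^2$ function $R\ge0$ on $\R/2\pi\Z$, one of the
	following holds.
	\begin{itemize}
		\item[(A)] We have $\mu=\ell\,\delta_0+R\,d\phi$. In this case set $K(P)=\ell\,W(0)\,\Omega$.
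		\item[(B)] The table is centrally symmetric and $\mu=\ell(\delta_0+\delta_\pi)+R\,d\phi$. In
		this case set $K(P)=2\ell\,W(0)\,\Omega$.
	\end{itemize}
	The \emph{jump times} of $P$ are the numbers $t(\phi)$ for which $R$ jumps at $\phi$.
\end{assumption}

The product $\ell\,W(0)$ is twice the area of a largest triangle in $P$ based on the flat
side. By the descriptions of $\Omega$ and $t$ in terms of area, $K(P)$ and the jump times are
invariant under orientation-preserving affine maps. Our three applications rest on the
following criterion, in which $\nu$ is determined by $K=K(P)$.

\begin{proposition}\label{prop:criterion}
	Let $P$ satisfy Assumption \ref{assump:table}, with $1<K(P)<4$ and $K(P)\ne2$. If
	$(\nu,\sigma)$ is Diophantine for every jump time $\sigma$ of $P$, then $P$ has an escaping
	ball.
\end{proposition}

To prove it, we turn solutions of a pendulum into orbits of $T$. The idea of describing outer
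billiards by an oscillator in continuous time is due to Boyland \cite{Boyland}, who used an
impact oscillator. Let $\kappa$ be the push-forward of the measure $\Omega W\mu$ under
$\phi\mapsto t(\phi)$. It is a $2$-periodic measure on $\R$. Let $\kappa^*$ be its translate by
$1$. We consider the equation of measures
\begin{equation}\label{eqn:billiard}
	\ddot y=-\saw y\,\kappa-\saw{y+1/2}\,\kappa^*.
\end{equation}
Call a continuous solution on $[N,\infty)$ \emph{regular} if its one-sided derivatives are
positive, $y(t)\to\infty$, and for $t>N$ we have $y(t)\notin\Z+1/2$ at the atoms of $\kappa$
and $y(t)\notin\Z$ at the atoms of $\kappa^*$.

\begin{lemma}\label{lemma:orbit}
	Let $P$ satisfy Assumption \ref{assump:table}. Let $y$ be a regular solution of
	(\ref{eqn:billiard}), with $j_0<2y(N)<j_0+1$ for an integer $j_0$. For $j>j_0$ define $t_j$
	by $y(t_j)=j/2$. Then there are points $x_j$, for $j\ge j_0$, such that:
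	\begin{enumerate}
		\item $T$ is defined at $x_j$, and $Tx_j=x_{j+1}$;
		\item the distance from $x_j$ to the point in which it is reflected is
		$2\dot y(t_{j+1})/(\Omega W)$, with $W$ evaluated at the normal of the supporting line;
		\item $x_{j_0}$ is the image of $(y(N),\dot y(N^+))$ under an affine bijection of $\R^2$
		which depends only on $P$, $N$ and $j_0$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	For $x\in\R^2$ let $f_x(\phi)=x\cdot\bn(\phi)-h(\phi)$, and regard $g_x=f_x/W$ as a function
	of $t$. Since $f_x(\phi+\pi)=-f_x(\phi)-W(\phi)$, we have
	\begin{equation}\label{eqn:antiperiodic}
		g_x(t+1)=-1-g_x(t).
	\end{equation}
	With primes denoting derivatives in $\phi$,
	\begin{equation}\label{eqn:gdot}
		\dot g_x=\Omega\,(Wf_x'-W'f_x).
	\end{equation}
	We have $f_x+f_x''=-\mu$ and $W+W''=\mu+\mu^*$, where $\mu^*$ is the translate of $\mu$ by
	$\pi$. So
	\[
		(Wf_x'-W'f_x)'=Wf_x''-W''f_x=-W\mu-f_x\,(\mu+\mu^*),
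	\]
	and therefore
	\begin{equation}\label{eqn:linear}
		\ddot g_x=-(1+g_x)\,\kappa-g_x\,\kappa^*.
	\end{equation}
	This is a linear differential equation, with linear jump conditions for $\dot g_x$ at the
	integers. For fixed $t$, the map $x\mapsto(g_x(t),\dot g_x(t^+))$ is an affine bijection of
	$\R^2$, since its linear part is
	$x\mapsto(x\cdot\bn/W,\ \Omega(W\,x\cdot\bn'-W'x\cdot\bn))$. Hence every solution of
	(\ref{eqn:linear}) on an interval equals $g_x$ for a unique $x$.

	Set $t_{j_0}=N$. On $[t_j,t_{j+1}]$ put $F_j=2y-j-1$, which takes values in $[-1,0]$. In the
	interior of this interval,
	\[
		\big(2\saw y,\ 2\saw{y+1/2}\big)=
		\begin{cases}(1+F_j,\ F_j)&\text{if $j$ is even,}\\ (F_j,\ 1+F_j)&\text{if $j$ is odd.}\end{cases}
	\]
	Translation by $1$ exchanges $\kappa$ and $\kappa^*$. Comparing (\ref{eqn:billiard}) with
	(\ref{eqn:linear}), we find a unique point $x_j$ with $F_j(t)=g_{x_j}(t+j)$ on
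	$[t_j,t_{j+1}]$. Item (3) holds by construction.

	Let $\tau=t_{j+1}+j$, and let $\phi$ be the angle with $t(\phi)=\tau$. We have
	$y(t_{j+1})=(j+1)/2$. For either parity of $j$, regularity says that $\kappa$ has no atom at
	$\tau$. So $\phi$ is not an atom of $\mu$. Moreover $\dot y$ is continuous at $t_{j+1}$: one
	of the two measures in (\ref{eqn:billiard}) has no atom there, and the coefficient of the
	other one vanishes.

	From $F_j(t_{j+1})=0$ we get $g_{x_j}(\tau)=0$. From $F_{j+1}(t_{j+1})=-1$ and
	(\ref{eqn:antiperiodic}) we get $g_{x_{j+1}}(\tau)=0$. Thus both points lie on the supporting
	line with normal $\bn(\phi)$. For a point $x=\bp(\phi)+r\bn'(\phi)$ of this line,
	(\ref{eqn:gdot}) shows that both one-sided derivatives of $g_x$ at $\tau$ equal $\Omega Wr$.
	Using (\ref{eqn:antiperiodic}) once more,
	\[
		\dot g_{x_j}(\tau)=2\dot y(t_{j+1})=\dot g_{x_{j+1}}(\tau+1)=-\dot g_{x_{j+1}}(\tau).
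	\]
	So $x_j=\bp+r\bn'$ and $x_{j+1}=\bp-r\bn'$, where $r=2\dot y(t_{j+1})/(\Omega W)>0$. This
	proves (1) and (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
	Away from its atoms, $\kappa$ has density $\rho=\Omega^2W^3R$ with respect to $dt$. The
	function $W$ is continuous, positive and piecewise $C^2$. Hence $\rho$ is a $2$-periodic,
	piecewise $C^2$ function of $t$, and it jumps exactly at the jump times of $P$.

	In case (A), the measure $\kappa$ has atoms of mass $K(P)$ at the even integers, and
	$\kappa^*$ has them at the odd integers. So (\ref{eqn:billiard}) is the sawtooth pendulum
	with
	\[
		K=K(P),\qquad a=1/2,\qquad \rho_0(t)=\rho(t),\qquad \rho_1(t)=\rho(t+1).
	\]
	In case (B), we have $\kappa=\kappa^*$, with atoms of mass $K(P)/2$ at all integers. Since
	$\saw y+\saw{y+1/2}=\saw{2y+1/2}$, the substitution $Y=2y+1/2$ turns (\ref{eqn:billiard})
	into $\ddot Y=-2\saw Y\kappa$. This is the sawtooth pendulum with
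	\[
		K=K(P),\qquad a=0,\qquad \rho_0=2\rho,\qquad\rho_1=0.
	\]
	In both cases, the condition imposed on solutions of the pendulum at the integers is the
	condition at the atoms in the definition of regularity.

	Corollary \ref{cor:range} thus gives an open set of initial conditions whose solutions of
	(\ref{eqn:billiard}) are regular, with $\dot y=\alpha t+O(1)$ for some $\alpha>0$. Shrink it
	to a bounded open set on which $j_0<2y(N)<j_0+1$ for a single $j_0$. By Lemma
	\ref{lemma:orbit}, the points $x_{j_0}$ fill an open set on which all forward iterates of $T$
	are defined. From $y=\alpha t^2/2+O(t)$ we get $\dot y(t_{j+1})=\sqrt{\alpha j}+O(1)$
	uniformly. By item (2) of the lemma, $|x_j|/\sqrt j$ lies between two positive constants for
	all large $j$.
\end{proof}

Next we locate $K(P)$. For caps, it falls in the range of the constant accelerator mode for a
simple geometric reason.

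\begin{lemma}\label{lemma:K}
	In case (A) of Assumption \ref{assump:table}, we have $K(P)<3$. If there are two distinct
	parallel supporting lines through the two endpoints of the flat side, then $K(P)>2$.
\end{lemma}

\begin{proof}
	The table contains a triangle of height $W(0)$ based on the flat side. Under the additional
	hypothesis, it is contained in a parallelogram with the same base and height. Both
	inclusions are strict, as $P$ has only one flat side. A strictly larger table has strictly
	smaller $\Omega$.

	It remains to compute $\ell\,W(0)\,\Omega$ for these two polygons. By affine invariance we
	may use a unit square and the triangle with vertices $(0,0)$, $(0,1)$, $(-1,0)$. Both have
	$\ell=W(0)=1$. For the square, $\widetilde W(s)=1+|s|$, and (\ref{eqn:Omega}) gives
	$\Omega=2$. For the triangle, $\widetilde W(s)$ equals $|s|$, $1$ and $1+s$ on
	$(-\infty,-1]$, $[-1,0]$ and $[0,\infty)$, respectively, and $\Omega=3$.
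\end{proof}

We check the Diophantine condition in two steps. First we find it at special parameters. Then
we spread it along analytic families.

\begin{lemma}\label{lemma:rational}
	If $K\in(0,4)$ is rational but not an integer, and $\sigma$ is rational, then $(\nu,\sigma)$
	is Diophantine.
\end{lemma}

\begin{proof}
	The number $\zeta=e^{2\pi i\nu}$ satisfies $\zeta+\zeta^{-1}=2-K$. So it is algebraic, and it
	is not a root of unity because $2-K$ is not an algebraic integer. We use Baker's theorem
	\cite[Theorem 3.1]{Baker}: a non-zero linear form in fixed logarithms of algebraic numbers,
	with integer coefficients bounded by $H\ge2$, has modulus at least $H^{-C}$, where $C$ depends
	only on the logarithms. Applied to $m\log\zeta-2l\log(-1)=2\pi i(m\nu-l)$, it gives
	$\|m\nu\|\ge c|m|^{-\gamma}$ for $m\ne0$. If $D$ is the denominator of $\sigma$, then
	$\|m\nu+k\sigma\|\ge\|Dm\nu\|/D$.
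\end{proof}

\begin{lemma}\label{lemma:family}
	Let $\nu$ and $\sigma$ be real-analytic functions on an open interval $I$. Suppose that the
	closure of $\{(\nu(d),\sigma(d)):d\in I\}$ contains a Diophantine pair. Then
	$(\nu(d),\sigma(d))$ is Diophantine for all $d\in I$ outside a set of Hausdorff dimension
	zero.
\end{lemma}

\begin{proof}
	It suffices to consider $d$ in a non-degenerate compact interval $J\subset I$. Let $E$ be the
	real vector space of functions on $I$ spanned by $1,\nu,\sigma$. By analyticity,
	$\|F\|_J=\max_J|F|$ is a norm on $E$. Choose $d_i\in I$ such that $(\nu(d_i),\sigma(d_i))$
	tends to a Diophantine pair. Then $F\mapsto\lim F(d_i)$ is a linear functional on $E$, and it
	is bounded since $E$ has finite dimension. Hence there are $c,\gamma>0$ with
	\begin{equation}\label{eqn:norm}
		\|m\nu+k\sigma+l\|_J\ge cH^{-\gamma}
		\quad\text{for }m,k,l\in\Z,\ m\ne0,\ H=|m|+|k|.
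	\end{equation}

	We claim that there are $C$ and $r$ such that, for all $F\in E$ with $\|F\|_J=1$ and all
	small $\delta>0$, the set $\{d\in J:|F(d)|<\delta\}$ is covered by at most $C$ intervals of
	length $C\delta^{1/r}$. At any point of $J$, such an $F$ has a non-zero derivative of some
	order $i\ge0$. A bound $|F^{(i)}|\ge c_1>0$ then holds on an interval around the point, for
	all nearby $F$. If $i=0$, the set misses this interval for small $\delta$. If $i\ge1$, then
	by Rolle's theorem $F$ takes each of the values $\pm\delta$ at most $i$ times in the
	interval, so the set has at most $2i+1$ components there. On a component of length $\Lambda$,
	the $i$-th finite difference with step $\Lambda/i$ gives $c_1(\Lambda/i)^i\le2^i\delta$. The
	claim follows from the compactness of $J$ and of the unit sphere of $E$.

	Fix a large number $A$. If the pair at $d$ is not Diophantine, then
	$|m\nu(d)+k\sigma(d)+l|<H^{-A}$ for infinitely many triples $(m,k,l)$ with $m\ne0$. For each
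	$H$, only $O(H^2)$ triples satisfy this inequality anywhere on $J$. By (\ref{eqn:norm}) and
	the claim, each of them confines $d$ to $O(1)$ intervals of length $O(H^{-(A-\gamma)/r})$. So
	the exceptional set in $J$ has Hausdorff dimension at most $3r/(A-\gamma)$. Let $A\to\infty$.
\end{proof}

The Diophantine pair that we need for caps is supplied by the common limit of all shallow
caps.

\begin{example}\label{example:parabola}
	Consider the parabolic cap $P=\{x_2^2-1\le x_1\le0\}$. Here $\ell=2$ and $W(0)=1$. We have
	$\widetilde W(s)=(1+|s|/2)^2$ for $|s|\le2$, and $\widetilde W(s)=2|s|$ otherwise. Since
	\[
		\int_0^2\frac{ds}{(1+s/2)^4}=\frac7{12},\qquad\int_2^\infty\frac{ds}{4s^2}=\frac18,
	\]
	we get $\Omega=17/12$ and $K(P)=17/6$. The normals at the ends of the arc have $s=\pm2$, so
	the jump times are $\pm7/17$ modulo $1$. By Lemma \ref{lemma:rational}, the corresponding
	pairs are Diophantine. In particular the parabolic cap has an escaping ball.
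\end{example}

We can now prove Theorems \ref{theorem:caps}, \ref{theorem:segments} and
\ref{theorem:stadium}.

\begin{proof}[Proof of Theorem \ref{theorem:caps}]
	Choose coordinates in which the lines are $\{x_1=d\}$, and the oval $O$ lies in
	$\{x_1\ge0\}$ and contains the origin. Its support function $h_O$ is real-analytic. Let
	$P_d=O\cap\{x_1\le d\}$. Let $A_1,A_2$ be the endpoints of its flat side, and let
	$\phi_1\in(0,\pi)$ and $\phi_2\in(\pi,2\pi)$ be the normal angles of $O$ at these points. All
	four depend analytically on $d$. The table $P_d$ is of type (A), where $R=h_O+h_O''$ on
	$[\phi_1,\phi_2]$ and $R=0$ elsewhere. Its jump times are $t(\phi_1)$ and $t(\phi_2)$.

	The difference $\phi_2-\phi_1$ increases strictly from $0$ to $2\pi$. Let $d_*$ be the value
	of $d$ at which it equals $\pi$. For $d<d_*$ the cap is $P_d$. For $d>d_*$ it is the other
	piece, and the same argument applies after a half-turn. So let $0<d<d_*$.

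	Then $\phi_2-\pi<\phi_1$, and the width of $P_d$ is
	\[
		W(\phi)=\begin{cases}
			A_1\cdot\bn(\phi)+h_O(\phi+\pi)&\text{for }0\le\phi\le\phi_2-\pi,\\
			(A_1-A_2)\cdot\bn(\phi)&\text{for }\phi_2-\pi\le\phi\le\phi_1,\\
			h_O(\phi)-A_2\cdot\bn(\phi)&\text{for }\phi_1\le\phi\le\pi.
		\end{cases}
	\]
	In the middle range there are parallel supporting lines through $A_1$ and $A_2$. So
	$2<K(P_d)<3$ by Lemma \ref{lemma:K}. The integral of $W^{-2}$ over each of the three ranges
	is analytic in $d\in(0,d_*)$. Hence so are $K(P_d)$, $\nu$, and the two jump times.

	Near the origin, $\partial O$ is a graph $x_1=cx_2^2+O(x_2^3)$ with $c>0$. Apply the affine
	map $(x_1,x_2)\mapsto(x_1/d-1,\ x_2\sqrt{c/d})$. As $d\to0$, the curved side of the image of
	$P_d$ converges in $C^1$ to that of the parabolic cap. The widths converge uniformly, and the
	normals at the two ends converge. By affine invariance and Example \ref{example:parabola},
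	each of the pairs $(\nu,t(\phi_1))$ and $(\nu,t(\phi_2))$ tends to a Diophantine pair. By
	Lemma \ref{lemma:family}, both pairs are Diophantine for all $d\in(0,d_*)$ outside a set of
	Hausdorff dimension zero. For such $d$, Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:segments}]
	Place $S_\theta$ so that its arc has normal angles in $[\pi-\theta,\pi+\theta]$. It is of type
	(A), with $\ell=2\sin\theta$ and $W(0)=1-\cos\theta$.

	Suppose first that $\theta\le\pi/2$. The statement about Hausdorff dimension is then Theorem
	\ref{theorem:caps} for the disk, with $d=1-\cos\theta$. We have
	$W(\phi)=1-\cos(\theta+|\phi|)$ for $|\phi|\le\theta$, and $W(\phi)=2\sin\theta\sin\phi$ for
	$\theta\le\phi\le\pi-\theta$. A primitive of $(1-\cos u)^{-2}$ is
	$-\frac12\cot\frac u2-\frac16\cot^3\frac u2$. With $c=\cos\theta$, this gives
	\[
		\int_0^\theta\frac{d\phi}{W^2}=\frac{4+3c}{6\sin^3\theta},\qquad
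		\int_\theta^{\pi-\theta}\frac{d\phi}{W^2}=\frac{3c}{6\sin^3\theta},\qquad
		\Omega=\frac{8+9c}{6\sin^3\theta}.
	\]
	So $K$ and the jump times modulo $1$ are
	\[
		K(S_\theta)=\frac{8+9c}{3(1+c)}\in\Big[\frac83,\frac{17}6\Big),\qquad
		\sigma=\pm\frac{4+3c}{8+9c}.
	\]
	If $c$ is rational, then Lemma \ref{lemma:rational} and Proposition \ref{prop:criterion} give
	an escaping ball.

	Now suppose that $\theta>\pi/2$, and put $\beta=\pi-\theta\in(0,\pi/2)$. Then
	$W(\phi)=1+\cos(\beta-|\phi|)$ for $|\phi|\le\beta$, and $W(\phi)=2$ for
	$\beta\le\phi\le\pi-\beta$. With $A=\frac12\tan\frac\beta2+\frac16\tan^3\frac\beta2$, we get
	\[
		\Omega=2A+\frac{\pi-2\beta}4,\qquad K(S_\theta)=2\sin\beta\,(1+\cos\beta)\,\Omega,\qquad
		\sigma=\pm\frac A\Omega.
	\]
	These are analytic in $\beta\in(0,\pi/2)$. So is $\nu$, because $0<K<3$ by Lemma
	\ref{lemma:K}. As $\beta\to\pi/2$, we have $K\to8/3$ and $\sigma\to\pm1/2$. By Lemmas
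	\ref{lemma:rational} and \ref{lemma:family}, the pairs $(\nu,\sigma)$ are Diophantine outside
	a set of Hausdorff dimension zero. Since $K$ is analytic and tends to $8/3$, it equals $2$
	for at most countably many $\beta$.

	Finally, $W\le2$ gives $\Omega\ge\pi/4$, and so
	$K\ge\frac\pi2(\sin\beta+\frac12\sin2\beta)$. The function in parentheses is concave on
	$[0,\pi/2]$. It exceeds $0.66$ at $\beta=\pi/9$ and at $\beta=\pi/2$. Hence $K>1$ for
	$\pi/9\le\beta<\pi/2$, that is, for $\pi/2<\theta\le8\pi/9$. Proposition
	\ref{prop:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:stadium}]
	With its straight sides vertical, the stadium has $h(\phi)=1+\frac\ell2|\sin\phi|$. It is of
	type (B) with $R\equiv1$, so it has no jump times. We have $W(0)=2$ and
	$\widetilde W(s)=2\sqrt{1+s^2}+\ell|s|$. Substituting $r=\ell s/2$ in (\ref{eqn:Omega}),
	\[
		K=4\ell\,\Omega=4\int_0^\infty\frac{dr}{\big(r+\sqrt{1+4r^2/\ell^2}\big)^2}.
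	\]
	Thus $K$ is a strictly increasing function of $\ell$, and
	$K<4\int_0^\infty(1+r)^{-2}dr=4$. In particular $K=2$ for at most one value of $\ell$. The
	mean of $W$ over $[0,\pi]$ is $2+2\ell/\pi$, so Jensen's inequality gives
	\[
		K\ge\frac{\pi\ell}{(1+\ell/\pi)^2}.
	\]
	The right side exceeds $1$ at $\ell=1/2$. Hence $1<K<4$ for all $\ell\ge1/2$, and Proposition
	\ref{prop:criterion} applies unless $K=2$.
\end{proof}

\end{document}
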